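\documentclass[12pt]{amsart}
\title{Undecidable function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ai}{AI statement}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic zero which is neither algebraically closed nor real closed. We show that every function field over $k$ interprets $(\Nn,+,\cdot)$. Together with known results, this shows that $k(t)$ is undecidable for every field $k$, except possibly when $k$ is algebraically closed of characteristic zero.
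\end{abstract}

\maketitle

\section{Introduction}

Recall that a \emph{function field} over a field $k$ is a finitely generated extension $F/k$ of positive transcendence degree. In transcendence degree one, a \emph{place} of $F/k$ is a normalized discrete valuation $w$ on $F$ which is trivial on $k$. Its residue field $k(w)$ is a finite extension of $k$. A field is \emph{undecidable} if its complete theory in the language of rings is undecidable, and \emph{hereditarily undecidable} if every subtheory is undecidable. The following question goes back to work of Mal'cev \cite{Malcev} and R.~Robinson \cite{Robinson} in the 1960s:
\begin{quote}
Is every function field undecidable? In particular, is $k(t)$ undecidable for every field $k$?
\end{quote}
In positive characteristic the answer is yes, by a theorem of Eisentr\"ager and Shlapentokh \cite{ES}. In characteristic zero, the known arguments need special information about $k$, such as an ordering, a suitable valuation, or largeness. (A field is \emph{large} if every smooth curve with a rational point has infinitely many.) One difficulty with arbitrary $k$ is that it need not be definable in $F$. For example, automorphisms show that $k=\Qq(t_1,t_2,\ldots)$ is not definable in $k(t)$.

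We show that no special information is needed.

\begin{theorem}[{= Theorem~\ref{thm:main-copy}}] \label{thm:main}
Let $F$ be a function field in one variable over a field $k$ of characteristic zero. Suppose that some place of $F/k$ has a residue field which is not algebraically closed. Then $F$ interprets $(\Nn,+,\cdot)$, and is hereditarily undecidable.
\end{theorem}

If $k$ is neither algebraically closed nor real closed, then every place satisfies the hypothesis, by the Artin--Schreier theorem. If $k$ is real closed and $F$ is formally real, then some place does, by the Artin--Lang theorem. A function field of transcendence degree $d\ge2$ is a function field in one variable over $k(t_1,\ldots,t_{d-1})$. Combining Theorem~\ref{thm:main} with \cite{ES}, we therefore get the following.

\begin{corollary} \label{cor}
Let $F$ be a decidable function field over a field $k$. Then $F/k$ has characteristic zero and transcendence degree one, and either $k$ is algebraically closed, or $k$ is real closed and $F$ is not formally real. In particular, if $k(t)$ is decidable then $k$ is algebraically closed of characteristic zero.
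\end{corollary}

Undecidability in characteristic zero was already known in a number of cases, among them these:
\begin{itemize}
\item The field $k(t)$, for $k$ real closed (Mal'cev \cite{Malcev}) or formally real (R.~Robinson \cite{Robinson}).
\item Formally real function fields (Denef \cite{Denef}, Moret-Bailly \cite{MB}).
\item Function fields over subfields of $p$-adic fields, for $p$ odd (Kim and Roush \cite{KR2}, Moret-Bailly \cite{MB}, Eisentr\"ager \cite{E2}).
\item Function fields over $\Cc$ in at least two variables (Kim and Roush \cite{KR1}, Eisentr\"ager \cite{E1}).
\item Function fields in one variable over a large field $k$ such that $k(\sqrt{-1})$ is not algebraically closed (Becher, Daans and Dittmann \cite{BDD}, Daans \cite{Daans}).
\end{itemize}
The last item is the closest to Theorem~\ref{thm:main}, which removes the assumption of largeness. To our knowledge, the theorem is new even for $\Qq^{\mathrm{ab}}(t)$ and $\Qq^{\mathrm{solv}}(t)$. It has two limitations. First, the last four items concern the existential theory with parameters, and we prove nothing about that fragment. Second, we do not settle the cases left in Corollary~\ref{cor}, notably $\Cc(t)$. That field was only recently shown to be unstable; see \cite{CFTY}.

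Our strategy comes from Johnson and Ye's proof that infinite strongly stable fields are algebraically closed \cite{JY}. They pass to a finite extension which has a Kummer extension of degree $\ell$, and observe that the generic type of the $\ell$th powers has trivial additive stabilizer. Exploiting this along a Morley sequence, they build a configuration in which one element stores arbitrarily many others. Their entries are unpacked one step at a time, which is enough to contradict strong dependence. For undecidability, all the entries must be recovered by a single formula (Lemma~\ref{config}).

We achieve this by storing the entries as roots of a polynomial and testing for them in the Brauer group. The central step is Lemma~\ref{store}, where a homogeneous sequence from Ramsey's theorem plays the part of the Morley sequence, and an explicit form of the trivial stabilizer singles out one root at a time. This works when each definable set of constants meets only finitely many classes modulo $\ell$th powers. In the opposite case we store the classes themselves.

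Some other ingredients are also borrowed. Testing valuations with algebras or norm forms is a standard method \cite{Rumely,KR2,BDD}, as is defining constants by a curve with no non-constant points \cite{Robinson,Koenigsmann,Poonen}. Power classes of translates are used to produce instability in \cite{Duret,CFTY}, and Ramsey theory is applied to power classes in \cite{BS,IL}.

\section{The proof}

Throughout, ``definable'' allows parameters, and quotients by definable equivalence relations count as definable sets. A \emph{definable family} is the collection of instances of one formula, as its parameters range over a definable set.

Let $\ell$ be a prime, and let $F$ be a field with a fixed primitive $\ell$th root of unity $\zeta$. For $a,b\in F^\times$, the \emph{symbol} $(a,b)\in\Br(F)$ is the class of the algebra generated by $x,y$ subject to $x^\ell=a$, $y^\ell=b$ and $xy=\zeta yx$. We will use the following standard results.

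\begin{fact}[{\cite[Chapters 4, 6 and 7]{GS}}] \label{residue}
The symbol is bimultiplicative and takes values in $\Br(F)[\ell]$. If $F$ is a function field in one variable over a field $k\ni\zeta$ of characteristic zero, then for each place $w$ there is a homomorphism $\partial_w:\Br(F)[\ell]\to k(w)^\times/(k(w)^\times)^\ell$, the \emph{residue} at $w$, which sends $(a,b)$ to the class of the reduction of
\[
(-1)^{w(a)w(b)}\,a^{w(b)}\,b^{-w(a)}.
\]
\end{fact}

\begin{fact}[{Faddeev, see \cite[Section 6.4]{GS}}] \label{faddeev}
Let $k\ni\zeta$ have characteristic zero. If a class in $\Br(k(t))[\ell]$ has trivial residue at every closed point of the affine line, then it comes from $\Br(k)$.
\end{fact}

\begin{fact}[{see \cite{TMR}}] \label{tmr}
A structure in a finite language which interprets $(\Nn,+,\cdot)$, possibly with parameters, is hereditarily undecidable.
\end{fact}

Here is the configuration that we will look for.

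\begin{lemma} \label{config}
Let $X$ be an infinite definable set in a structure $M$. Suppose that the finite subsets of $X^2$ form a definable family. Then $M$ interprets $(\Nn,+,\cdot)$.
\end{lemma}
\begin{proof}
We can quantify over finite subsets of $X$ and over functions between them. So the relation $|A|=|B|$ is definable, and the quotient by it is $\Nn$. We have $|C|=|A|+|B|$ if and only if $C$ is a disjoint union of sets of sizes $|A|$ and $|B|$. We have $|C|=|A|\cdot|B|$ if and only if there are functions $C\to A$ and $C\to B$ which induce a bijection $C\to A\times B$.
\end{proof}

The next two lemmas are well known.

\begin{lemma} \label{constants}
Let $C$ be a smooth projective geometrically irreducible curve over a field $k$ of characteristic zero. Then some infinite subset of $k$ is definable in $k(C)$.
\end{lemma}
\begin{proof}
For each prime $p$, take an elliptic curve $E_p: y^2=q(x)$ over $\Qq$ with $j$-invariant $1/p$. By Northcott's theorem, only finitely many of the points $(n,\sqrt{q(n)})$ with $n\in\Zz$ are torsion. After a quadratic twist, we may therefore assume that $E_p(\Qq)$ is infinite. The curve $E_p$ has potentially multiplicative reduction at $p$ and nowhere else, so these curves are pairwise non-isogenous over $\bar k$. The Jacobian of $C$ has only finitely many simple factors, so for some $p$ there is no non-constant map $C\to E_p$. Then $E_p(k(C))=E_p(k)$, and we take the $x$-coordinates of its affine points.
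\end{proof}

\begin{lemma} \label{kummer}
Let $k$ be a field of characteristic zero which is not algebraically closed. Then there are a prime $\ell$ and a finite extension $k'/k$ such that $k'$ contains the $\ell$th roots of unity and some element of $k'$ is not an $\ell$th power.
\end{lemma}
\begin{proof}
Take a non-trivial finite Galois extension $L/k$, and let $k_1$ be the fixed field of a subgroup of prime order $\ell$. Put $k'=k_1(\zeta)$. As $[k':k_1]<\ell$, the extension $Lk'/k'$ is cyclic of degree $\ell$, and Kummer theory applies.
\end{proof}

We can now begin the main argument.

\begin{theorem} \label{thm:main-copy}
Let $F$ be a function field in one variable over a field $k$ of characteristic zero, with a place whose residue field is not algebraically closed. Then $F$ interprets $(\Nn,+,\cdot)$, and is hereditarily undecidable.
\end{theorem}

By Fact~\ref{tmr}, only the first assertion needs proof. Replacing $k$ by its algebraic closure in $F$, we may write $F=k(C)$ with $C$ smooth, projective and geometrically irreducible. Apply Lemma~\ref{kummer} to the given residue field, obtaining $\ell$ and $k'$. Then $C$ has a $k'$-point. The field $k'(C)$ is finite over $F$, hence interpretable in $F$, so we may replace $k$ by $k'$ and $F$ by $k'(C)$.

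\begin{remark} \label{setting}
At this point $C$ has a $k$-point, $k$ contains $\zeta$, and some $c\in k^\times$ is not an $\ell$th power. We fix $c$, and record some consequences and notation.
\begin{enumerate}
\item Let $V=k^\times/(k^\times)^\ell$, written additively as a vector space over $\Ff_\ell$, and let $[a]\in V$ be the class of $a$. Since $k$ is algebraically closed in $F$, the space $V$ embeds in $F^\times/(F^\times)^\ell$. So the image in $V$ of a definable subset of $k^\times$ is a definable set.

\item By Riemann--Roch, there is $t\in F$ whose only pole is at the given $k$-point and has order prime to $\ell$. Then $[F:k(t)]$ is prime to $\ell$. Hence above every closed point $\theta$ of the affine $t$-line there is a place $w$ of $F$ whose ramification index $e_w$ and residue degree are both prime to $\ell$. Call such a place \emph{good}. If $w$ is good, $\alpha\in k(\theta)^\times$, and $\alpha^{e_w}$ is an $\ell$th power in $k(w)$, then taking norms shows that $\alpha$ is an $\ell$th power in $k(\theta)$.

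\item For fixed $r$, the relation $\sum_{i=1}^r(a_i,b_i)=0$ is definable in $F$. Indeed, it says that a certain algebra of dimension $\ell^{2r}$, whose structure constants are polynomials in $\zeta$ and the $a_i,b_i$, is a matrix algebra.

\item Let $a_i\in k(t)^\times$, and let $b_i\in k[t]$ be monic. If $\beta=\sum_i(a_i,b_i)\in\Br(k(t))$ has trivial residue at every closed point of the affine line, then $\beta=0$, and so its image in $\Br(F)$ is $0$. To see this, note that $\beta$ comes from $\Br(k)$ by Fact~\ref{faddeev}. Embed $k(t)$ in $k((u))$ by $t\mapsto u^{-\ell}$. Every monic polynomial becomes an $\ell$th power, so $\beta$ vanishes in $\Br(k((u)))$. But $\Br(k)\to\Br(k((u)))$ is injective.
\end{enumerate}
\end{remark}

We will verify the hypothesis of Lemma~\ref{config} in each of two complementary cases.

\medskip\noindent
\textbf{Case 1.} \emph{Every definable subset of $k^\times$ has finite image in $V$.}
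\medskip

Fix an infinite definable set $S\subseteq k$, by Lemma~\ref{constants}. For $s,s'\in k$ put
\[
\mu(s,s')=\frac{s-cs'}{1-c}.
\]
Then $\mu(s,s)=s$, and
\begin{equation*}
s'-\mu(s,s')=\frac{s'-s}{1-c},\qquad s-\mu(s,s')=c\,\bigl(s'-\mu(s,s')\bigr). \tag{$\ast$}
\end{equation*}
So when $s\ne s'$, the differences $s-\mu(s,s')$ and $s'-\mu(s,s')$ have different classes in $V$. This says that the partition of $k$ into power classes has trivial additive stabilizer, with a witness that depends definably on $s$ and $s'$.

Consider the definable set
\[
A=\{x+\epsilon\,\mu(s,s') : x\in S\cup\{0\},\ s,s'\in S,\ \epsilon=\pm1\}\subseteq k.
\]
By assumption, the classes of the non-zero differences of elements of $A$ span a finite subspace $\Delta\subseteq V$. Let $\Gamma\subseteq k^\times$ be a finite set of representatives for $\Delta$.

\begin{definition}
For $f\in F^\times$, let $Z(f)$ be the set of $b\in A$ for which there are $a,a'\in A\setminus\{b\}$ and $\gamma,\gamma'\in\Gamma$ such that
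\begin{equation*}
\Bigl(\frac{t-a}{t-a'},\,f\Bigr)=(c,\,t-b)+(\gamma,\,t-a)+(\gamma',\,t-a') \quad\text{in }\Br(F). \tag{$\dag$}
\end{equation*}
\end{definition}

By Remark~\ref{setting}(3), the sets $Z(f)$ form a definable family.

\begin{lemma} \label{sound}
For every $f\in F^\times$, the set $Z(f)$ is finite. If $f\in k[t]$, then $Z(f)$ consists of roots of $f$.
\end{lemma}
\begin{proof}
Let $b\in Z(f)$, and take a good place $w$ above $t=b$. Both $t-a$ and $t-a'$ are units at $w$. So the right side of ($\dag$) has residue $c^{e_w}$, which is non-trivial by Remark~\ref{setting}(2). If $w(f)$ were $0$, the left side would have trivial residue. Thus $f$ has a zero or a pole above $t=b$, and both assertions follow.
\end{proof}

We do not claim that every root of $f$ belongs to $Z(f)$. However, this becomes true once the roots have been translated by suitably independent elements.

\begin{lemma} \label{store}
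Let $B\subseteq S\cup\{0\}$ be finite and non-empty, and let $n\ge1$. There are $u_1,\ldots,u_n\in S$ with the following properties.
\begin{enumerate}
\item If $u_j+u_m-2u_i\in B-B$, then $i=j=m$.
\item For all $x_1,\ldots,x_n\in B$ and $\epsilon=\pm1$, the set $\{x_i+\epsilon u_i:1\le i\le n\}$ has the form $Z(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $s_1,s_2,\ldots\in S$ recursively so that
\begin{itemize}
\item $s_q+s_r-2s_p\notin B-B$, unless $p=q=r$;
\item $s_p-\mu(s_q,s_r)\notin B-B$, whenever $p,q,r$ are distinct.
\end{itemize}
This is possible because in each condition the term with the largest index has a non-zero coefficient, so each new term has to avoid only finitely many values. The first condition implies that $s_q-s_p\notin B-B$ for $p\neq q$. In particular, the $s_p$ are distinct.

Color each triple $p<q<r$ by the following list of classes, where $z$ ranges over $B-B$:
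\[
[z+s_p-\mu(s_q,s_r)],\qquad [z+s_r-\mu(s_p,s_q)],\qquad [s_q-\mu(s_p,s_q)].
\]
Each expression in brackets is a non-zero difference of two elements of $A$. So the classes lie in $\Delta$, and there are finitely many colors. By Ramsey's theorem, we may pass to an infinite subsequence and assume that all triples have the same color. Put $u_i=s_{2i}$. Then (1) holds.

For (2), let $b_j=x_j+\epsilon u_j$ and $f=\prod_{j=1}^n(t-b_j)$. The $b_j$ are distinct elements of $A$. By Lemma~\ref{sound}, it suffices to show that each $b_i$ lies in $Z(f)$. Fix $i$, and define
\[
a=x_i+\epsilon\,\mu(s_{2i},s_{2i+1}),\qquad a'=x_i+\epsilon\,\mu(s_{2i-1},s_{2i}),\qquad g=\frac{t-a}{t-a'}.
\]
By ($\ast$),
\[
b_i-a=\epsilon c\,\bigl(s_{2i+1}-\mu(s_{2i},s_{2i+1})\bigr),\qquad
b_i-a'=\epsilon\,\bigl(s_{2i}-\mu(s_{2i-1},s_{2i})\bigr).
\]
These are non-zero, and homogeneity gives $[g(b_i)]=[c]$. In particular, $a\ne a'$. For $j\ne i$, put $z=\epsilon(x_j-x_i)\in B-B$. Then
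\[
b_j-a=\epsilon\bigl(z+s_{2j}-\mu(s_{2i},s_{2i+1})\bigr),\qquad
b_j-a'=\epsilon\bigl(z+s_{2j}-\mu(s_{2i-1},s_{2i})\bigr).
\]
These are also non-zero. Either $2j<2i-1$ or $2j>2i+1$, so homogeneity gives $[g(b_j)]=0$.

Finally, $f(a)$ and $f(a')$ are products of non-zero differences of elements of $A$. So there are $\gamma,\gamma'\in\Gamma$ with $[\gamma]=-[f(a)]$ and $[\gamma']=[f(a')]$. On the affine line, the symbol $(g,f)$ has residue $g(b_j)$ at each $b_j$, residue $f(a)^{-1}$ at $a$, residue $f(a')$ at $a'$, and trivial residue elsewhere. These agree with the residues of the right side of ($\dag$) for $b=b_i$. By Remark~\ref{setting}(4), the identity ($\dag$) holds, so $b_i\in Z(f)$.
\end{proof}

It remains to undo the translations. Given five sets $U,P^+,P^-,Q^+,Q^-$, each of the form $Z(f)$, let $R$ be the set of $(x,y)\in S^2$ such that for some $u\in U$,
\[
x+u\in P^+,\qquad x-u\in P^-,\qquad y+u\in Q^+,\qquad y-u\in Q^-.
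\]
The sets $R$ form a definable family. They are all finite by Lemma~\ref{sound}, and the choice $U=Z(1)$ gives the empty set.

Now let $T=\{(x_i,y_i):1\le i\le n\}$ be any non-empty finite subset of $S^2$. Apply Lemma~\ref{store} to the set $B$ consisting of $0$ and all the $x_i$ and $y_i$. By part (2), we may take
\[
U=\{u_i:1\le i\le n\},\qquad P^\pm=\{x_i\pm u_i:1\le i\le n\},\qquad Q^\pm=\{y_i\pm u_i:1\le i\le n\}.
\]
Clearly $T\subseteq R$. Conversely, suppose that $u_i$ witnesses $(x,y)\in R$. Then $x+u_i=x_j+u_j$ and $x-u_i=x_m-u_m$ for some $j$ and $m$. Subtracting, we get $u_j+u_m-2u_i\in B-B$. By part (1), $i=j=m$, and so $x=x_i$. Likewise $y=y_i$, so $R=T$. Thus Lemma~\ref{config} applies to $S$, which finishes Case~1.

\medskip\noindent
\textbf{Case 2.} \emph{Some definable subset of $k^\times$ has infinite image $X\subseteq V$.}
\medskip

For $h\in F^\times$, consider the subspace
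\[
\Delta_h=\{[a]\in V:(a,h)=0\text{ in }\Br(F)\}.
\]

\begin{lemma} \label{subspaces}
There is a definable set $H\subseteq F^\times$ such that the spaces $\Delta_h$ with $h\in H$ are exactly the finite subspaces of $V$.
\end{lemma}
\begin{proof}
Let $N$ be the definable group of all $h\in F^\times$ with $(-t,h)=0$. Let $N_0$ be the subgroup of those $h\in N$ whose divisor is divisible by $\ell$, and put $H=N\setminus N_0$.

We first check that $H$ is definable. Send $h\in N_0$ to the class of $\frac1\ell\operatorname{div}(h)$ in the finite group $\Pic(C)[\ell]$. An element of the kernel has the form $ag^\ell$, with $g\in F^\times$, $a\in k^\times$ and $(-t,a)=0$. Taking the residue at a good place above $t=0$ shows that $a\in(k^\times)^\ell$. So $N_0$ is a finite union of cosets of $(F^\times)^\ell$, and $H$ is definable.

If $h\in H$, there is a place $w$ with $\ell\nmid w(h)$. Taking residues, we see that every class in $\Delta_h$ becomes trivial in the finite extension $k(w)$ of $k$. By Kummer theory, $\Delta_h$ is finite.

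Conversely, let $W\subseteq V$ be a finite subspace, and let $L/k$ be the corresponding Kummer extension. Thus $a\in k^\times$ is an $\ell$th power in $L$ if and only if $[a]\in W$. Take a primitive element $\eta_0$ of $L/k$. For each conjugate $\eta_1\ne\eta_0$, the equation $(\eta_1+n)^\ell=(\eta_0+n)^\ell$ has only finitely many solutions $n\in\Zz$. So there is $\eta=\eta_0+n\ne0$ with $L=k(\eta^\ell)$. Let $h\in k[t]$ be the minimal polynomial of $-\eta^\ell$, and let $\theta$ be the corresponding closed point, so that $k(\theta)\cong L$.

On the affine line, $(-t,h)$ has residue $\eta^\ell$ at $\theta$, residue $h(0)^{-1}=N_{L/k}(\eta)^{-\ell}$ at $0$, and trivial residue elsewhere. So $h\in N$ by Remark~\ref{setting}(4). At a good place $w$ above $\theta$ we have $\ell\nmid w(h)$, so $h\in H$.

Now let $a\in k^\times$. On the affine line, $(a,h)$ has residue $a$ at $\theta$ and trivial residue elsewhere. If $[a]\in W$, then $(a,h)=0$ by Remark~\ref{setting}(4). If $(a,h)=0$ in $\Br(F)$, then the residue $a^{e_w}$ at $w$ is trivial, so $[a]\in W$ by Remark~\ref{setting}(2). Thus $\Delta_h=W$.
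\end{proof}

We do not know that $V$ itself is definable. Nevertheless, for $x,y\in X$ the conditions $x\in\Delta_h$ and $x\pm y\in\Delta_h$ are definable. So we may use finite subspaces of $V$ as parameters, and quantify over them, provided that we only test membership of elements of these forms. Note that $X$ spans a space of infinite dimension, since it is infinite and $\Ff_\ell$ is finite.

\begin{lemma} \label{basis}
There is a definable family of subsets of $X$ which contains every non-empty finite linearly independent subset of $X$.
\end{lemma}
\begin{proof}
Let $e_1,\ldots,e_n\in X$ be linearly independent. Choose $d_1,\ldots,d_{n-1}\in X$ so that the $e_i$ and $d_i$ together are linearly independent. Our parameters will be $e_1$, $e_n$, and the five subspaces
\begin{gather*}
E=\langle e_i:i\le n\rangle,\qquad E'=\langle e_i-e_1:i\le n\rangle,\qquad D=\langle d_i:i<n\rangle,\\
G=\langle e_i+d_i:i<n\rangle,\qquad G'=\langle e_{i+1}+d_i:i<n\rangle.
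\end{gather*}
None of the formulas below depends on $n$.

For $x,y\in X\cap E$, write $x\to y$ if there is $d\in X\cap D$ with $x+d\in G$ and $y+d\in G'$. Then $e_i\to e_{i+1}$ for all $i<n$. If $x\to y$ is witnessed by $d=\sum_{i<n}\lambda_id_i$, then
\begin{equation*}
x=\sum_{i<n}\lambda_ie_i\qquad\text{and}\qquad y=\sum_{i<n}\lambda_ie_{i+1}. \tag{$\ddag$}
\end{equation*}

Put $E_j=\langle e_1,\ldots,e_j\rangle$, with $E_0=0$. Given a finite subspace $P$, call a finite subspace $Q$ \emph{$P$-closed} if $e_1\in Q$, and $y\in Q$ whenever $x\to y$ for some $x\in X\cap P\cap Q$. This is a definable condition on $P$ and $Q$. Since $E_n$ is $P$-closed, there is a least $j\ge1$ such that $E_j$ is $P$-closed.

We claim that every $P$-closed $Q$ contains this $E_j$. Certainly $E_1\subseteq Q$. Suppose that $E_i\subseteq Q$, where $1\le i<j$. As $E_i$ is not $P$-closed, there are $x\in X\cap P\cap E_i$ and $y\notin E_i$ with $x\to y$. Then $y\in Q$, and $y\in E_{i+1}$ by ($\ddag$). Hence $E_{i+1}\subseteq Q$, and the claim follows by induction.

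So the intersection of all $P$-closed subspaces is always one of $E_1,\ldots,E_n$. Each $E_j$ arises in this way, from $P=E_{j-1}$. Therefore the sets $X\cap E_j$ with $1\le j\le n$ form a definable family. Starting from $e_n$ and reversing the arrow, we get the same conclusion for the sets $X\cap E^i$, where $E^i=\langle e_i,\ldots,e_n\rangle$.

The coset $e_1+E'$ consists of the vectors in $E$ whose coordinates sum to $1$. Hence
\[
X\cap E_j\cap E^i\cap(e_1+E')
\]
is empty if $i>j$, equals $\{e_i\}$ if $i=j$, and contains both $e_i$ and $e_j$ if $i<j$. The union of those sets of this form which are singletons is $\{e_1,\ldots,e_n\}$, as required.
\end{proof}

As in Case~1, we store an arbitrary finite set by translating it by independent elements. Given a set $U$ from the family in Lemma~\ref{basis} and finite subspaces $W,P,Q\subseteq V$, let
\[
R=\{(x,y)\in(X\cap W)^2 : x+u\in P\text{ and }y+u\in Q\text{ for some }u\in U\}.
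\]
These sets, together with the empty set, form a definable family. All its members are finite, because $W$ is finite.

Let $T=\{(x_i,y_i):1\le i\le n\}$ be any non-empty finite subset of $X^2$, and let $W$ be the span of the $x_i$ and $y_i$. Choose $u_1,\ldots,u_n\in X$ linearly independent modulo $W$, and take
\[
U=\{u_1,\ldots,u_n\},\qquad P=\langle x_i+u_i:i\le n\rangle,\qquad Q=\langle y_i+u_i:i\le n\rangle.
\]
Clearly $T\subseteq R$. Suppose that $u_i$ witnesses $(x,y)\in R$, and write $x+u_i=\sum_j\lambda_j(x_j+u_j)$. Reducing modulo $W$ gives $\lambda_i=1$ and $\lambda_j=0$ for $j\ne i$, so $x=x_i$. Likewise $y=y_i$, so $R=T$. Thus Lemma~\ref{config} applies to $X$. This finishes Case~2, and Theorem~\ref{thm:main-copy} is proved.

\begin{ai}
This paper was written by an AI system, which also found the proofs.
\end{ai}

\end{document}
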